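\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Stable solutions in $C^1$ domains]{Boundary estimates for stable solutions to semilinear elliptic equations in $C^1$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that stable solutions to $-\Delta u=f(u)$ with zero Dirichlet data are bounded in terms of their $L^1$ norm in every bounded $C^1$ domain of dimension $n\le9$, for every $f\ge0$. Previous bounds in this range of dimensions required a convex domain, or a convex nondecreasing $f$ and a $C^{1,1}$ boundary. For nondecreasing $f$ we also obtain an explicit rate of decay at the boundary. The constants do not depend on $f$, and the proofs cover sufficiently flat Reifenberg domains.
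\end{abstract}

\maketitle

\section{Introduction}

In dimensions $n\le9$, stable solutions to
\begin{equation}\label{eq:main}
\left\{\begin{array}{rclll}
-\Delta u&=&f(u)&\text{in}&\Omega\\
u&=&0&\text{on}&\p\Omega
\end{array}\right.
\end{equation}
satisfy interior estimates as soon as $f\ge0$. The known estimates up to the boundary need more: either $\Omega$ is convex, or $f$ is convex and nondecreasing and $\p\Omega$ is $C^{1,1}$. Here we show that the sign of $f$ alone gives a global $L^\infty$ bound in every bounded $C^1$ domain. As far as we know, for $3\le n\le9$ this was open even in smooth nonconvex domains.

Our starting point is a barrier construction for linear equations due to Torres-Latorre \cite{Tor26} and to Andrade and Torres-Latorre \cite{AT26}. Their barriers are built from a regularized distance which, at each point, only sees the flatness of the boundary at the scale of that point. We combine them with a change of the dependent variable, after which they apply to \eqref{eq:main} and involve $f$ only through its integral. A sweeping argument bounds that integral, and we can then blow up at a rough boundary without losing the Dirichlet condition.

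Along the way we prove a Liouville theorem in the half-space for limits of stable solutions (Theorem \ref{thm:liouville}), which needs neither convexity nor monotonicity of the nonlinearities.

\subsection{Main results}
Throughout, $2\le n\le9$, $f\in C^1([0,\infty))$ is nonnegative, and $d$ denotes the distance to $\R^n\setminus\Omega$. We begin with the \emph{global bound}.

\begin{thm}\label{thm:bound}
There are $\delta>0$ and $C$, depending only on $n$, such that the following holds. Let $\Omega$ be a bounded $(\delta,r_0)$-flat domain in the sense of Definition \ref{defn:flat}, and let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a nonnegative stable solution to \eqref{eq:main}. Then
\[
\|u\|_{L^\infty(\Omega)}\le Cr_0^{-n}\|u\|_{L^1(\Omega)}.
\]
In particular, this holds in every bounded $C^1$ domain, with $r_0$ depending only on $\Omega$.
\end{thm}

No modulus of continuity can be added to this estimate. Indeed, for $f(t)=\lambda((1-t)^+)^2$ the solution is stable, takes values in $[0,1]$, and tends to $1$ in $\Omega$ as $\lambda\to\infty$. Monotonicity of $f$ rules out such boundary layers, and we then recover the \emph{boundary growth} found in \cite{Tor26} for linear equations.

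\begin{thm}\label{thm:modulus}
In the setting of Theorem \ref{thm:bound}, assume also that $f$ is nondecreasing and that $\Omega$ is $(\omega,r_0)$-flat with $\omega\le\delta$. Then, for every $x\in\Omega$ with $d(x)\le r_0$,
\[
\frac{u(x)}{d(x)}\le\frac{C}{r_0^{n+1}}\|u\|_{L^1(\Omega)}\exp\left(C\int_{d(x)}^{r_0}\omega(s)\frac{\dd s}{s}\right).
\]
Moreover, $[u]_{C^\alpha(\overline\Omega)}\le Cr_0^{-n-\alpha}\|u\|_{L^1(\Omega)}$. The constants $C$ and $\alpha>0$ depend only on $n$.
\end{thm}

These results answer Brezis' question on the boundedness of extremal solutions \cite{Bre03} in $C^1$ domains, with no convexity assumption of either kind.

\begin{cor}\label{cor:extremal}
Let $\Omega$ be a bounded $C^1$ domain, or a domain as in Theorem \ref{thm:bound}. Let $f$ be nondecreasing, with $f(0)>0$ and $f(t)/t\to\infty$ as $t\to\infty$. Then the extremal solution to $-\Delta u=\lambda f(u)$ in $\Omega$, $u=0$ on $\p\Omega$, belongs to $C^2(\Omega)\cap C^\alpha(\overline\Omega)$.
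\end{cor}

The range $n\le9$ is optimal, since for $n\ge10$ the extremal solution for $f(t)=e^t$ in the unit ball is $-2\log|x|$ \cite{JL73}. We do not treat Lipschitz domains with large constant, or nonlinearities that change sign. Our constants come from a compactness argument and are not explicit.

\subsection{Background}
The monograph \cite{Dup11} covers the general theory of stable solutions. We only recall the results on their boundedness.

Crandall and Rabinowitz \cite{CR75} treated exponential and power nonlinearities for $n\le9$. The case of a general convex $f$ was raised by Brezis and V\'azquez \cite{BV97} and by Brezis \cite{Bre03}. It was solved by Nedev \cite{Ned00} for $n\le3$, and by Cabr\'e and Capella \cite{CC06} in balls for $n\le9$. Cabr\'e \cite{Cab10} obtained bounds for $n\le4$ and arbitrary $f$ in convex domains, and Villegas \cite{Vil13} covered nonconvex domains for $n=4$ and convex $f$.

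Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS20} then reached the optimal range $n\le9$. They proved interior H\"older estimates for all $f\ge0$, and deduced global bounds in convex $C^1$ domains by moving planes. In nonconvex domains, they proved global H\"older estimates when $\p\Omega$ is $C^3$ and $f$ is nonnegative, nondecreasing, and convex. Cabr\'e \cite{Cab22} gave quantitative proofs, and Erneta \cite{Ern24} lowered the regularity of the boundary to $C^{1,1}$, under the same hypotheses on $f$. These are the results closest to ours.

Those boundary estimates test the stability inequality with a radial derivative of $u$. This function must vanish on the boundary, which is why a smooth flattening of $\p\Omega$ is needed. We only use it after blowing up. The monotonicity of $f$ is replaced by Lemma \ref{lem:potential}, and its convexity by Lemma \ref{lem:homogeneous}.

From \cite{CFRS20} we borrow the interior estimate, the weighted test function, the use of a Pohozaev identity to bound the normal derivative, and the strategy of blowing down. Lemma \ref{lem:potential} relies on Serrin's sweeping principle, in the form used in \cite{ClS87,BCN97}. Regularized distances as a source of barriers go back at least to Lieberman \cite{Lie85}.

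\subsection{Plan of the paper}
Section \ref{sect:prelim} fixes the notation. Section \ref{sect:aux} contains the interior estimates, the bound on the primitive of $f$, and the statement of the Liouville theorem. The barriers are constructed in Section \ref{sect:barriers}, and the main results are proved in Section \ref{sect:main}. Appendix \ref{sect:app} contains the proof of the Liouville theorem.

\section{Preliminaries}\label{sect:prelim}

\subsection{Setting}
We write $x=(x',x_n)$, $\nabla'=\nabla_{x'}$, and $\R^n_+=\{x_n>0\}$, and we identify $\p\R^n_+$ with $\R^{n-1}$. For $\xi\in\R^{n-1}$, $B_r'(\xi)$ is the ball of $\R^{n-1}$, and
\[
B_r^+(\xi):=B_r(\xi)\cap\R^n_+,\qquad D_{R,t}(\xi):=B_R'(\xi)\times(0,t).
\]
The center is omitted when it is the origin. Constants $c,C>0$ depend only on $n$ unless we say otherwise. For $t_0\ge0$ we set
\[
F_{t_0}(t):=\int_{t_0}^{\max\{t,t_0\}}f(s)\dd s.
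\]

\begin{defn}
A \emph{stable solution} in an open set $U$ is a nonnegative $u\in C^2(U)$ such that $-\Delta u=f(u)$, for some nonnegative $f\in C^1([0,\infty))$, and
\[
Q(\varphi):=\int_U|\nabla\varphi|^2-f'(u)\varphi^2\ge0\quad\text{for all }\varphi\in C^{0,1}_c(U).
\]
\end{defn}

Stable solutions are superharmonic and belong to $W^{3,p}_{\rm loc}$ for all $p<\infty$. They remain stable solutions, with a different $f$, after rigid motions, dilations, and multiplication by positive constants. In a domain they are either positive or identically zero, and we only need to consider the first case.

\begin{defn}\label{defn:flat}
Let $r_0>0$, and let $\omega:(0,\infty)\to[0,1)$ be continuous and nondecreasing. A domain $\Omega$ is \emph{$(\omega,r_0)$-flat} if for every $\xi\in\p\Omega$ and $r\in(0,r_0]$ there is a unit vector $\nu$ such that $\ell(y):=(y-\xi)\cdot\nu$ satisfies
\[
B_r(\xi)\cap\{\ell>r\omega(r)\}\subset B_r(\xi)\cap\Omega\subset\{\ell>-r\omega(r)\}.
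\]
When $\omega$ is a constant $\delta$, we say that $\Omega$ is \emph{$(\delta,r_0)$-flat}.
\end{defn}

This is Reifenberg's flatness condition. Given $\delta>0$, a bounded $C^1$ domain satisfies it for some $r_0$ and some $\omega\le\delta$ with $\omega(0^+)=0$. Our blow-up limits will lie in the following class.

\begin{defn}\label{defn:S}
A function $v$ on $\R^n_+$ belongs to $\cS$ if it is the locally uniform limit of positive stable solutions $u_k$ in open sets $U_k$, where each compact subset of $\R^n_+$ lies in $U_k$ for all large $k$. The nonlinearities may depend on $k$.
\end{defn}

\section{Auxiliary results}\label{sect:aux}

In a flat domain, the distance function is almost affine at each scale.

\begin{lem}\label{lem:geometry}
Let $\Omega$ be bounded and $(\omega,r_0)$-flat with $\omega\le\frac1{32}$.
\begin{enumerate}
\item If $\xi,r,\ell$ are as in Definition \ref{defn:flat}, then $|d-\ell|\le r\omega(r)$ in $\Omega\cap B_{r/2}(\xi)$. In particular, if $s=d(x)\in(0,r_0/4]$, there is an affine function $\ell_x$ with $|\nabla\ell_x|=1$ and
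\begin{equation}\label{eq:affine}
|d-\ell_x|\le4s\,\omega(4s)\quad\text{in }B_s(x).
\end{equation}
\item Every $x\in\Omega$ is joined by a path in $\{d\ge d(x)/2\}$ to a point $y$ with $d(y)\ge\max\{d(x),r_0/4\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y\in\Omega\cap B_{r/2}(\xi)$. The ball with center $y$ and radius $(\ell(y)-r\omega(r))^+$ is contained in $\Omega$, and the point $y-(\ell(y)+r\omega(r))\nu$ is not in $\Omega$. This gives the first estimate. For \eqref{eq:affine}, take $r=4s$ and a point $\xi\in\p\Omega$ closest to $x$.

If $d(x)\ge r_0/4$, (2) holds with $y=x$. Otherwise, \eqref{eq:affine} gives $d(x+t\nabla\ell_x)\ge\frac34s+t$ for $0\le t\le s/2$. The endpoint of this segment has $d\ge\frac54s$, and we repeat the construction until $d\ge r_0/4$.
\end{proof}

We will use the following interior estimate as a black box.

\begin{thm}[{\cite[Theorem 1.2]{CFRS20}}]\label{thm:CFRS}
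Let $n\le9$, and let $u$ be a stable solution in $B_1$. Then $\|u\|_{C^\alpha(\overline{B_{1/2}})}\le C\|u\|_{L^1(B_1)}$, where $C$ and $\alpha\in(0,\frac12]$ depend only on $n$.
\end{thm}

It implies a Harnack inequality. The constant $\theta$ below is fixed for the rest of the paper.

\begin{lem}\label{lem:interior}
There is $\theta=\theta(n)\in(0,1)$ such that every stable solution in $B_r(x)$ satisfies
\begin{gather}
\theta u(x)\le u\le Cu(x)\ \text{ in }B_{r/4}(x),\qquad r^\alpha[u]_{C^\alpha(B_{r/4}(x))}\le Cu(x),\label{eq:harnack}\\
\int_{B_{r/4}(x)}|\nabla u|^2+uf(u)\le Cr^{n-2}u(x)^2.\label{eq:energy}
\end{gather}
\end{lem}

\begin{proof}
Since $u$ is superharmonic, $\int_{B_r(x)}u\le|B_r|u(x)$. Theorem \ref{thm:CFRS} then gives the H\"older bound, and $u\le Cu(x)$ in $B_{r/2}(x)$. The same bound in $B_{3r/4}(y)$, for $y\in B_{r/4}(x)$, gives $u(x)\le Cu(y)$. For \eqref{eq:energy}, take a cutoff $\zeta$ supported in $B_{r/2}(x)$ and use
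\[
\int f(u)\zeta=-\int u\Delta\zeta,\qquad\int|\nabla u|^2\zeta=\int uf(u)\zeta+\frac12\int u^2\Delta\zeta.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:compact}
The convergence in Definition \ref{defn:S} holds in $H^1_{\rm loc}(\R^n_+)$. Every $v\in\cS$ is superharmonic and satisfies \eqref{eq:harnack} and the gradient bound in \eqref{eq:energy}, with $r=x_n$. Every locally bounded sequence in $\cS$ has a subsequence that converges to an element of $\cS$, locally uniformly and in $H^1_{\rm loc}(\R^n_+)$.
\end{lem}

\begin{proof}
Let $w=u_k-u_l$, and let $\zeta\in C_c^\infty(\R^n_+)$ be nonnegative. Then
\[
\int|\nabla w|^2\zeta=-\int w\zeta\Delta w+\frac12\int w^2\Delta\zeta.
\]
Since $\int|\Delta w|\zeta\le-\int(u_k+u_l)\Delta\zeta$ is bounded, the right-hand side tends to zero as $k,l\to\infty$. The estimates thus pass to the limit. The last statement follows from \eqref{eq:harnack}, the Arzel\`a-Ascoli theorem, and a diagonal argument.
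\end{proof}

Next we control the primitive of $f$. The point of case (i) below is that boundary layers can only occur at heights that $u$ reaches far from the boundary.

\begin{lem}\label{lem:potential}
Let $\Omega$ be bounded and $(\frac1{32},r_0)$-flat, and let $u\in C(\overline\Omega)$ be a positive stable solution to \eqref{eq:main}. Assume that either
\[
\text{\rm(i)}\ \ t_0=\max_{\{d\ge r_0/8\}}u,\qquad\text{or}\qquad\text{\rm(ii)}\ \ t_0=0\text{ and $f$ is nondecreasing}.
\]
Then, for every $x\in\Omega$,
\begin{equation}\label{eq:potential}
\int_{B_{d(x)/8}(x)}F_{t_0}(u)\le Cd(x)^{n-2}u(x)^2,\qquad F_{t_0}(\theta u(x))\le C\frac{u(x)^2}{d(x)^2}.
\end{equation}
\end{lem}

\begin{proof}
The second inequality follows from the first and \eqref{eq:harnack}. In case (ii), the first follows from $F_0(t)\le tf(t)$ and \eqref{eq:energy}.

In case (i), set $r=d(x)/4$ and $B=B_r(x)$. Let $g$ be a locally Lipschitz function on $\R$ with $g=0$ on $(-\infty,t_0]$ and $0\le g\le f$ on $[0,\infty)$. Let $\phi$ minimize
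\[
J(\phi):=\int_B\left(\frac12|\nabla\phi|^2-\int_0^{\phi(y)}g(\min\{s,u(y)\})\dd s\right)\mathrm dy
\]
in $H^1_0(B)$. As $g(\min\{s,u(y)\})$ is bounded and Lipschitz, $\phi$ exists, belongs to $C^2(B)\cap C(\overline B)$, and solves $-\Delta\phi=g(\min\{\phi,u\})\ge0$. In $\{\phi>u\}$ we have $-\Delta(\phi-u)=g(u)-f(u)\le0$, so this set is empty. Therefore
\[
0\le\phi\le u\quad\text{and}\quad-\Delta\phi=g(\phi)\le f(\phi)\quad\text{in }B.
\]

Let $\gamma:[0,1]\to\Omega$ be the path from $x$ given by Lemma \ref{lem:geometry}, and let $\phi_s$ be the translate of $\phi$ to the ball $B^s:=B_r(\gamma(s))\Subset\Omega$. The set of $s$ such that $\phi_s\le u$ in $B^s$ is closed and contains $0$. It is also open. Indeed, for such $s$, the function $w=u-\phi_s\ge0$ is positive on $\p B^s$ and satisfies $-\Delta w\ge f(u)-f(\phi_s)\ge-Kw$ for some $K$. By the strong maximum principle, $w>0$ in $\overline{B^s}$.

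Hence $\phi_1\le u$ in $B^1$. Since $B^1\subset\{d\ge r_0/8\}$, we get $\phi\le t_0$. Then $\phi$ is harmonic, so $\phi\equiv0$ and $\min J=0$. Take a cutoff $0\le\zeta\le1$ supported in $B$ and equal to $1$ in $B_{r/2}(x)$. From $J(\zeta u)\ge0$ and Lemma \ref{lem:interior},
\[
\int_{B_{r/2}(x)}\int_0^{u(y)}g(s)\dd s\dd y\le\frac12\int|\nabla(\zeta u)|^2\le Cr^{n-2}u(x)^2.
\]
We conclude by letting $g$ increase to $f\chi_{(t_0,\infty)}$.
\end{proof}

Finally, we state the Liouville theorem. A limit $v\in\cS$ need not solve an equation, so we keep track of the limit $P$ of the potentials $F_{t_0}(u)$.

\begin{thm}\label{thm:liouville}
Let $v\in\cS$, let $P\ge0$ be a Radon measure on $\R^n_+$, and let $L>0$. Assume that:
\begin{enumerate}
\item[(a)] $v\le\min\{1,Lx_n\}$ in $\R^n_+$;
\item[(b)] for every $\varphi\in C_c^\infty(\R^n_+)$,
\[
\int\Big(\p_nv\,\nabla v\cdot\nabla\varphi-\frac12|\nabla v|^2\p_n\varphi\Big)\mathrm dx+\int\p_n\varphi\dd P=0;
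\]
\item[(c)] $P(B_{x_n/8}(x))\le Lx_n^{n-2}v(x)^2$ for all $x\in\R^n_+$, and $P\le Lx_n^2\dd x$ in $\{0<x_n<1\}$.
\end{enumerate}
Then $v\equiv0$.
\end{thm}

The proof is in Appendix \ref{sect:app}.

\section{Barriers}\label{sect:barriers}

Here we bound solutions near the boundary in terms of the integral of $f$. Stability is not used in this section.

We start with a version for Reifenberg flat domains of the locally regularized distance of \cite{Tor26} and \cite[Proposition 4.1]{AT26}. As in those works, the error at a point only involves the flatness at a comparable scale.

\begin{prop}\label{prop:distance}
There are $\delta_0\in(0,\frac1{32}]$ and $C_1$, depending only on $n$, with the following property. If $\Omega$ is bounded and $(\omega,r_0)$-flat with $\omega\le\delta_0$, there is a smooth function $\varrho$ on $\{0<d<r_0/6\}$ such that
\[
\frac d2\le\varrho\le2d,\qquad|\nabla\varrho|\ge\frac12,\qquad|\Delta\varrho|\le C_1\frac{\omega(10\varrho)}{\varrho}|\nabla\varrho|^2.
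\]
\end{prop}

\begin{proof}
Take a Whitney cover of $\Omega$ by balls $B_j=B_{s_j/8}(x_j)$, $s_j=d(x_j)$, with bounded overlap. Let $\varphi_j\in C_c^\infty(B_j)$ be a partition of unity with $s_j|\nabla\varphi_j|+s_j^2|D^2\varphi_j|\le C$. With the affine functions of \eqref{eq:affine}, define $\varrho:=\sum_j\varphi_j\ell_{x_j}$.

Let $s=d(x)<r_0/6$. If $x\in B_j$, then $\frac89s\le s_j\le\frac87s$ and $B_{s/2}(x)\subset B_{s_j}(x_j)$. By \eqref{eq:affine}, $|\ell_{x_j}-\ell_x|\le9s\,\omega(5s)$ in $B_{s/2}(x)$, and hence $|\nabla\ell_{x_j}-\nabla\ell_x|\le C\omega(5s)$. Differentiating $\varrho-\ell_x=\sum_j\varphi_j(\ell_{x_j}-\ell_x)$, we find that, at $x$,
\[
\frac{|\varrho-d|}{s}+|\nabla\varrho-\nabla\ell_x|+s|D^2\varrho|\le C\omega(5s).
\]
The statement follows if $\delta_0$ is small.
\end{proof}

We decrease $\delta_0$ so that $C_1\delta_0\le\frac12$. A concave function of $\varrho$ is then a supersolution. For constant $\omega$, it plays the role of the power $\varrho^{1-\varepsilon}$ in \cite[Lemma 4.2]{AT26}.

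\begin{lem}\label{lem:super}
Let $\Omega$ be as in Proposition \ref{prop:distance}, and let $0<\sigma\le r_0/8$. There is a $C^2$ function $h$ on $\{0<d\le\sigma\}$, vanishing continuously on $\p\Omega$, such that
\[
\Delta h<0,\qquad|\nabla h|\ge1,\qquad d\le h\le Cd\exp\left(C_1\int_d^\sigma\omega(s)\frac{\dd s}s\right).
\]
\end{lem}

\begin{proof}
Set $h:=2\Phi(\varrho)$, where $\Phi(0)=0$ and
\[
\Phi'(s)=\exp\left(\int_s^{2\sigma}\Big(C_1\frac{\omega(10t)}t+\frac1\sigma\Big)\mathrm dt\right),\qquad0<s\le2\sigma.
\]
Since $\Phi'\ge1$, we have $h\ge d$ and $|\nabla h|\ge1$. Moreover,
\[
\Delta h=2\Phi'(\varrho)\left(\Delta\varrho-\Big(C_1\frac{\omega(10\varrho)}\varrho+\frac1\sigma\Big)|\nabla\varrho|^2\right)<0.
\]
For $t<s$ we have $\Phi'(t)\le e^2(s/t)^{1/2}\Phi'(s)$, so $\Phi(s)\le2e^2s\Phi'(s)$. Thus $h\le Cd\,\Phi'(2d)$. The upper bound follows, because $\int_{2d}^{2\sigma}\omega(10t)\frac{\mathrm dt}t\le\int_d^\sigma\omega(t)\frac{\mathrm dt}t+\delta_0\log20$.
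\end{proof}

The lower bound on $|\nabla h|$ is what allows us to use this barrier for semilinear equations.

\begin{prop}\label{prop:barrier}
Let $\Omega$ and $\sigma$ be as in Lemma \ref{lem:super}, and let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a nonnegative solution to \eqref{eq:main}. Let $t_0\ge0$ and $T,b>0$ be such that
\[
u\le T\ \text{ in }\{0<d\le\sigma\},\qquad T\le b\sigma,\qquad F_{t_0}(T)\le b^2.
\]
Then
\[
u\le t_0+Cb\,d\exp\left(C_1\int_d^\sigma\omega(s)\frac{\dd s}s\right)\quad\text{in }\{0<d\le\sigma\}.
\]
\end{prop}

\begin{proof}
Let $V:=\psi(u)$, where
\[
\psi(t):=\int_{t_0}^{\max\{t,t_0\}}\exp\big(b^{-2}F_{t_0}(s)\big)\dd s.
\]
We have $1\le\psi'\le e$ on $(t_0,T]$, and hence $(u-t_0)^+\le V\le eT$ in $\{0<d\le\sigma\}$. Where $u>t_0$,
\begin{equation}\label{eq:V}
\Delta V=\psi'(u)f(u)\left(\frac{|\nabla u|^2}{b^2}-1\right).
\end{equation}
It suffices to prove $V\le eb\,h$. This holds on $\p\Omega$, and also on $\{d=\sigma\}$, where $eb\,h\ge eT$. If it failed, $V-eb\,h$ would have a positive maximum at a point with $0<d<\sigma$. There $u>t_0$ and $|\nabla V|=eb|\nabla h|\ge eb$, so $|\nabla u|\ge b$. By \eqref{eq:V}, $\Delta V\ge0>eb\,\Delta h$ at that point, which is impossible at a maximum.
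\end{proof}

\section{Boundedness and regularity in \texorpdfstring{$C^1$}{C1} domains}\label{sect:main}

Both theorems follow from the next statement, which keeps the largest values of $u$ away from the boundary.

\begin{prop}\label{prop:key}
There are $\delta\in(0,\delta_0]$ and $\kappa\in(0,\frac18]$, depending only on $n$, with the following property. Let $\Omega$ be bounded and $(\delta,r_0)$-flat, let $u$ and $t_0$ be as in Lemma \ref{lem:potential}, and let $M=\max u$. If $t_0\le\kappa M$, then
\[
u<\theta M\quad\text{in }\{0<d<\kappa r_0\}.
\]
\end{prop}

\begin{proof}
Suppose that, for every large $k$, there is a counterexample with $\delta=\kappa=1/k$. Denote its data by $\Omega_k,d_k,r_k,u_k,f_k,t_k$, and let $F_k$ be the function $F_{t_k}$ associated to $f_k$. After multiplying by a constant and dilating, we may assume that
\[
\max u_k=1,\qquad\min\{d_k(x):u_k(x)\ge\theta\}=1.
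\]
Then $t_k\le1/k$, $r_k>k$, and $u_k\le\theta$ in $\{0<d_k\le1\}$. After a rigid motion, the minimum is attained at $e_n$, and $0\in\p\Omega_k$. In particular, $u_k(e_n)=\theta$.

Fix $R>2$, and let $\nu_k$ be the vector of Definition \ref{defn:flat} for $\xi=0$ and $r=R$. By Lemma \ref{lem:geometry}, $|d_k-x\cdot\nu_k|\le R/k$ in $\Omega_k\cap B_{R/2}$. Evaluating at $e_n$ gives $\nu_k\to e_n$. Hence each compact subset of $\R^n_+$ lies in $\Omega_k$ for large $k$, and $d_k\to x_n$ uniformly on it. By \eqref{eq:harnack} and \eqref{eq:potential}, along a subsequence,
\[
u_k\to v\in\cS,\qquad F_k(u_k)\dd x\rightharpoonup P,
\]
where $P\ge0$ is a Radon measure on $\R^n_+$. Since $v$ is superharmonic and $v(e_n)=\theta$, we have $0<v\le1$. We will reach a contradiction by checking the hypotheses of Theorem \ref{thm:liouville}.

We first claim that
\begin{equation}\label{eq:lowlevels}
F_k(\theta\tau)\le C\big(\tau^2+k^{-2}\big)\quad\text{for all }\tau\in[0,1].
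\end{equation}
A maximum point of $u_k$ has $d_k\ge1$. By Lemma \ref{lem:geometry}, it is joined within $\{d_k\ge\frac12\}$ to a point $y$ with $d_k(y)\ge k/4$. If $\tau\ge u_k(y)$, then $u_k=\tau$ at some point of this path, and we apply \eqref{eq:potential} there. If $\tau<u_k(y)$, then $F_k(\theta\tau)\le F_k(\theta u_k(y))\le Ck^{-2}$, again by \eqref{eq:potential}.

By \eqref{eq:lowlevels} with $\tau=1$, Proposition \ref{prop:barrier} applies with $\sigma=1$, $T=\theta$, $\omega\equiv1/k$, and $b=C$. It gives
\[
u_k\le t_k+Cd_k^{1-C_1/k}\quad\text{in }\{0<d_k\le1\}.
\]
Thus $v\le Cx_n$, and (a) holds.

On each compact subset of $\R^n_+$ we have $u_k>t_k$ for large $k$, since $v>0$. There,
\[
\operatorname{div}\Big(\p_nu_k\nabla u_k-\frac12|\nabla u_k|^2e_n\Big)=\p_nu_k\,\Delta u_k=-\p_n\big(F_k(u_k)\big).
\]
As $u_k\to v$ in $H^1_{\rm loc}$, we obtain (b).

The first part of (c) is the limit of \eqref{eq:potential}. In $\{0<d_k\le1\}$ we may take $\tau=u_k/\theta$ in \eqref{eq:lowlevels}. Hence $P\le Cv^2\dd x\le Cx_n^2\dd x$ in $\{0<x_n<1\}$, which is the second part.

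Theorem \ref{thm:liouville} now gives $v\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Let $\delta$ and $\kappa$ be as in Proposition \ref{prop:key}, let $M=\max u>0$, and let $t_0=\max_{\{d\ge r_0/8\}}u$. Either $M<t_0/\kappa$, or Proposition \ref{prop:key} shows that $M$ is attained in $\{d\ge\kappa r_0\}$. In both cases, Theorem \ref{thm:CFRS} gives
\begin{equation}\label{eq:final}
M\le\frac1\kappa\max_{\{d\ge\kappa r_0\}}u\le Cr_0^{-n}\int_{\{d\ge\kappa r_0/2\}}u.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:modulus}]
Now we take $t_0=0$ and $\sigma=\kappa r_0$. By Proposition \ref{prop:key}, $u\le\theta M$ in $\{0<d\le\sigma\}$. So $M$ is attained at a point with $d\ge\sigma$, and \eqref{eq:potential} gives $F_0(\theta M)\le CM^2/\sigma^2$. Proposition \ref{prop:barrier}, with $T=\theta M$ and $b=CM/\sigma$, yields
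\[
u\le CM\frac d{r_0}\exp\left(C_1\int_d^{r_0}\omega(s)\frac{\dd s}s\right)\quad\text{in }\{0<d\le\sigma\}.
\]
This bound is trivial where $\sigma\le d\le r_0$. Together with Theorem \ref{thm:bound}, it proves the first estimate.

For the second one, let $x,y\in\overline\Omega$ with $d(x)\ge d(y)$, and set $r=\min\{d(x),r_0\}$. Since $C_1\delta\le\frac12$ and $\alpha\le\frac12$, both $u(x)$ and $u(y)$ are at most $CM(r/r_0)^\alpha$. It follows that $|u(x)-u(y)|\le CM(|x-y|/r_0)^\alpha$. This is immediate if $|x-y|\ge r/4$, and otherwise it follows from \eqref{eq:harnack}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:extremal}]
The extremal solution is the increasing limit, as $\lambda\uparrow\lambda^*$, of the minimal classical solutions $u_\lambda$. They are constructed by monotone iteration \cite[Chapter 3]{Dup11}, which applies here because flat domains are regular for the Dirichlet problem.

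Each $u_\lambda$ is stable. Otherwise, let $\phi>0$ be the first eigenfunction of $-\Delta-\lambda f'(u_\lambda)$. Since $\Delta\phi$ is bounded and $-\Delta u_\lambda\ge\lambda f(0)>0$, $\phi$ is at most a multiple of $u_\lambda$. Then $u_\lambda-\varepsilon\phi$ is a nonnegative supersolution for small $\varepsilon$, contradicting minimality.

Let $\phi_1>0$ be the first Dirichlet eigenfunction of $-\Delta$, with eigenvalue $\lambda_1$. Testing the equation gives $\lambda\int f(u_\lambda)\phi_1=\lambda_1\int u_\lambda\phi_1$. As $f$ is positive and superlinear, $\lambda^*$ is finite and $\int u_\lambda\phi_1$ stays bounded as $\lambda\uparrow\lambda^*$. By \eqref{eq:final} and Theorem \ref{thm:modulus}, the $u_\lambda$ are bounded in $C^\alpha(\overline\Omega)$. Interior Schauder estimates complete the proof.
\end{proof}

\appendix
\section{Proof of Theorem \ref{thm:liouville}}\label{sect:app}

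For $u\in H^1_{\rm loc}$ and a Lipschitz function $\eta$, write $z=x\cdot\nabla u$ and
\[
\cI(u,\eta):=\int z^2|\nabla\eta|^2+2z\,\nabla u\cdot\nabla(\eta^2)-|\nabla u|^2\big((n-2)\eta^2+x\cdot\nabla(\eta^2)\big).
\]
The two identities below come from Sternberg and Zumbrun \cite{SZ98} and from \cite{CFRS20}. We include the computation because we need them as equalities.

\begin{lem}\label{lem:identities}
Let $u$ be a stable solution in $U$, and let $\cA:=(|D^2u|^2-|\nabla|\nabla u||^2)^{1/2}$. For every $\eta\in C_c^{0,1}(U)$,
\[
Q(|\nabla u|\eta)=\int|\nabla u|^2|\nabla\eta|^2-\int\cA^2\eta^2,\qquad Q(z\eta)=\cI(u,\eta).
\]
In particular, $\cI(v,\eta)\ge0$ for all $v\in\cS$ and $\eta\in C_c^{0,1}(\R^n_+)$.
\end{lem}

\begin{proof}
Let $\cL=-\Delta-f'(u)$. Then $\cL\p_iu=0$ and $\cL z=2f(u)$, and for $\phi\in\{\p_iu,z\}$,
\[
Q(\phi\eta)=\int\phi^2|\nabla\eta|^2+\int\eta^2\phi\,\cL\phi.
\]
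The first identity follows, since $\sum_iQ(\eta\,\p_iu)-Q(|\nabla u|\eta)=\int\cA^2\eta^2$. For the second, integrating by parts twice gives
\[
\int2f(u)z\eta^2=2\int\nabla u\cdot\nabla(z\eta^2)=\int2z\,\nabla u\cdot\nabla(\eta^2)-|\nabla u|^2\big((n-2)\eta^2+x\cdot\nabla(\eta^2)\big).
\]
The last statement follows from Lemma \ref{lem:compact}.
\end{proof}

The next lemma identifies the limits that will appear at infinity.

\begin{lem}\label{lem:homogeneous}
If $w\in\cS$ and $x\cdot\nabla w=0$, then $w$ is harmonic.
\end{lem}

\begin{proof}
Let $u_k\to w$ be as in Definition \ref{defn:S}, and let $f_k,Q_k,z_k,\cA_k$ be the associated quantities. Take $\varphi,\eta\in C_c^\infty(\R^n_+)$, with $\varphi\ge0$ and $\eta=1$ near $\operatorname{supp}\varphi$. In this proof, $C$ may depend on $w$ and $\varphi$.

Since $|\nabla w|^2$ is homogeneous of degree $-2$, we have $\int|\nabla w|^2x\cdot\nabla(\eta^2)=-(n-2)\int|\nabla w|^2\eta^2$. Hence
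\[
Q_k(z_k\eta)=\cI(u_k,\eta)\to\cI(w,\eta)=0.
\]
By Lemma \ref{lem:identities}, $Q_k(|\nabla u_k|\varphi)$ and $\int\cA_k^2\varphi^2$ are bounded. Also, $\int f_k(u_k)\varphi=-\int u_k\Delta\varphi$ is bounded. The form $Q_k$ is nonnegative, so its bilinear form satisfies the Cauchy-Schwarz inequality. Using $\cL z_k=2f_k(u_k)$, we get
\begin{equation}\label{eq:CS}
2\int f_k(u_k)|\nabla u_k|\varphi=Q_k(z_k\eta,|\nabla u_k|\varphi)\le CQ_k(z_k\eta)^{1/2}\to0.
\end{equation}

It remains to remove the factor $|\nabla u_k|$. For $b,\varepsilon\in(0,1)$, let $m:=(1+b^{-2}|\nabla u_k|^2)^{-\varepsilon/2}$. Then
\[
0\le1-m\le b^{-1}|\nabla u_k|,\qquad m|\nabla u_k|\le b^\varepsilon(1+|\nabla u_k|).
\]
At a point where $\nabla u_k\ne0$, choose coordinates in which $\nabla u_k$ is parallel to $e_n$. There $\cA_k^2\ge\sum_{i<n}(\p_{ii}u_k)^2$, and so
\[
|\nabla m\cdot\nabla u_k|\le\varepsilon|\p_{nn}u_k|\le\varepsilon\big(f_k(u_k)+\sqrt n\,\cA_k\big).
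\]
Since $mf_k(u_k)=-\operatorname{div}(m\nabla u_k)+\nabla m\cdot\nabla u_k$, we deduce that $\int mf_k(u_k)\varphi\le Cb^\varepsilon+C\varepsilon$. Therefore
\[
0\le-\int u_k\Delta\varphi=\int f_k(u_k)\varphi\le\frac1b\int f_k(u_k)|\nabla u_k|\varphi+Cb^\varepsilon+C\varepsilon.
\]
We let $k\to\infty$, using \eqref{eq:CS}, then $b\to0$, and finally $\varepsilon\to0$. This gives $\int w\Delta\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Suppose that $v\not\equiv0$, so that $v>0$. From now on, constants may depend on $L$. Set
\[
q:=\frac v{x_n}\le L,\qquad\mu:=-\Delta v\ge0,\qquad\Lambda:=|\nabla v|^2\dd x+P.
\]
Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and let $\chi_t(x):=\chi(x_n/t)$.

\smallskip
\emph{Step 1. The slope at the boundary.}
By Lemma \ref{lem:compact} and (c), $\Lambda(B_{x_n/8}(x))\le Cx_n^nq(x)^2$. Multiply by $x_n^{-n}$ and integrate in $x$. Since $y\in B_{x_n/8}(x)$ whenever $x\in B_{y_n/10}(y)$, we get
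\begin{equation}\label{eq:layer}
\Lambda(D_{R,t}(\xi))\le C\int_{D_{2R,2t}(\xi)}q^2\le CtR^{n-1}\qquad\text{for }0<t\le R.
\end{equation}

We will use Hopf's lemma in the following form: if $w\ge0$ is continuous and superharmonic in $B_2^+$, then $w\ge c\,x_n\inf_{B_{1/4}(e_n)}w$ in $B_1^+$. With \eqref{eq:harnack}, it gives $q\ge c\,q(\xi+te_n)$ in $B_t^+(\xi)$. Thus $q$ has a positive lower bound on bounded sets, and $a(\xi):=\liminf_{x\to\xi}q(x)$ satisfies
\begin{equation}\label{eq:hopf}
c\,q(\xi+te_n)\le a(\xi)\le L\qquad\text{for all }\xi\in\R^{n-1},\ t>0.
\end{equation}

Let $v_{\xi,r}(x):=v(\xi+rx)/r$, which belongs to $\cS$ and is at most $Lx_n$. We claim that, for every $\xi$,
\begin{equation}\label{eq:blowup}
v_{\xi,r}\to a(\xi)x_n\quad\text{in }H^1_{\rm loc}(\R^n_+)\text{ as }r\to0.
\end{equation}
The argument is classical, see \cite{CaS05}. By Lemma \ref{lem:compact}, it suffices to identify the limit $w$ along a sequence $r_j\to0$. The function $w-a(\xi)x_n$ is nonnegative and superharmonic. If it is not identically zero, it is at least $2\varepsilon$ in $B_{1/4}(e_n)$ for some $\varepsilon>0$. Let $a_j:=\inf_{B_{2r_j}^+(\xi)}q$, so that $a_j\to a(\xi)$. For large $j$, Hopf's lemma gives $v_{\xi,r_j}-a_jx_n\ge c\varepsilon x_n$ in $B_1^+$. Then $a(\xi)\ge a_j+c\varepsilon$, a contradiction.

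\smallskip
\emph{Step 2. A Rellich inequality.}
We show that, for every $b\ge0$ and every nonnegative $\zeta\in C_c^\infty(\R^n)$,
\begin{equation}\label{eq:rellich}
b\int\zeta\dd\mu+\frac12\int_{\R^{n-1}}(a-b)^2\zeta\dd\xi\le C\int_{\R^n_+}|\nabla\zeta|\big(|\nabla v-be_n|^2\dd x+\mathrm dP\big).
\end{equation}
Let $g:=v-bx_n$. Substituting $\nabla v=\nabla g+be_n$ in (b), we find
\[
b\int\varphi\dd\mu+\int\Big(\p_ng\,\nabla g\cdot\nabla\varphi-\frac12|\nabla g|^2\p_n\varphi\Big)\mathrm dx+\int\p_n\varphi\dd P=0.
\]
Take $\varphi=\zeta\chi_t$. The terms with $\nabla\zeta$ are bounded by the right-hand side of \eqref{eq:rellich}, and the term $\int\zeta\,\p_n\chi_t\dd P$ is nonnegative. Besides $b\int\zeta\chi_t\dd\mu$, we are left with $\int\zeta\,\p_n\chi_t\,\Theta(\nabla v)\dd x$, where $\Theta(p):=\frac12(p_n-b)^2-\frac12|p'|^2$. By Fubini's theorem, this integral equals
\[
\int_{\R^{n-1}}\frac1{|B_1'|}\int_{B_1'\times(1,2)}\chi'(y_n)\,\zeta(\xi+ty)\,\Theta(\nabla v_{\xi,t}(y))\dd y\dd\xi.
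\]
The inner integral is uniformly bounded by \eqref{eq:layer}. By \eqref{eq:blowup} and dominated convergence, the expression tends to $\frac12\int(a-b)^2\zeta\dd\xi$ as $t\to0$. This proves \eqref{eq:rellich}.

\smallskip
\emph{Step 3. The energy at large scales.}
Let $A(R):=\sup_\xi\int_{B_R'(\xi)}a^2$, which is finite, and let $\varepsilon\in(0,1)$. We apply \eqref{eq:rellich} with $b=0$ and then \eqref{eq:layer}. We estimate $q$ by \eqref{eq:hopf} where $x_n<\varepsilon R$, and by $1/x_n$ elsewhere. This gives
\[
\int_{B_R'(\xi)}a^2\le\frac CR\Lambda(D_{2R,2R}(\xi))\le\frac CR\int_{D_{4R,4R}(\xi)}q^2\le C\varepsilon A(R)+\frac C\varepsilon R^{n-3},
\]
where we covered $B_{4R}'(\xi)$ by a bounded number of balls of radius $R$. Taking the supremum in $\xi$ and fixing $\varepsilon$ small, we get $A(R)\le CR^{n-3}$.

If $n=2$, letting $R\to\infty$ contradicts $a>0$. So we assume from now on that $3\le n\le9$. By \eqref{eq:hopf} and \eqref{eq:layer},
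\begin{equation}\label{eq:large}
\int_{B_R'}v(x',t)^2\dd x'\le Ct^2R^{n-3},\qquad\int_{D_{R,t}}|\nabla v|^2\le CtR^{n-3}\qquad\text{for }0<t\le R.
\end{equation}

\smallskip
\emph{Step 4. The tangential derivatives near the boundary.}
Fix $R\ge1$, and let $C_R$ denote constants that also depend on $R$ and $v$. We prove, by an iteration of Campanato type, that
\begin{equation}\label{eq:tangential}
\int_{D_{R,t}}|\nabla'v|^2\le C_Rt^{5/2}\qquad\text{for }0<t\le\tfrac12.
\end{equation}
For $|\xi|\le R$ and $0<r\le1$, let
\[
E(\xi,r):=r^2+\min_{b\in\R}\frac1{|B_r^+|}\int_{B_r^+(\xi)}|\nabla v-be_n|^2.
\]
Write $E=E(\xi,r)$ and assume $E\le1$. The optimal $b$ is the mean of $\p_nv$ in $B_r^+(\xi)$. Integrating along vertical segments, we see that it lies between the infimum and the supremum of $q$ there. So $C_R^{-1}\le b\le L$, and \eqref{eq:rellich} and (c) give
\begin{equation}\label{eq:mass}
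\mu(B_{r/2}^+(\xi))\le C_Rr^{n-1}E.
\end{equation}

By \eqref{eq:harnack} and (a), the functions $v_{\xi,r}-bx_n$ are uniformly bounded in $C^\alpha(B_1^+)$. They vanish on $\{x_n=0\}$, so their $L^2(B_1^+)$ norm is at most $CE^{1/2}$. By interpolation, there is $\gamma=\gamma(n)>0$ such that
\begin{equation}\label{eq:sup}
\|v-bx_n\|_{L^\infty(B_r^+(\xi))}\le CrE^\gamma.
\end{equation}
Let $H$ be the harmonic function in $B_{r/2}^+(\xi)$ with the same boundary values as $v$. By the maximum principle and \eqref{eq:sup}, $0\le v-H\le CrE^\gamma$. Hence, by \eqref{eq:mass},
\[
\int_{B_{r/2}^+(\xi)}|\nabla(v-H)|^2=\int_{B_{r/2}^+(\xi)}(v-H)\dd\mu\le C_Rr^nE^{1+\gamma}.
\]
By the Dirichlet principle, $\int_{B_{r/2}^+(\xi)}|\nabla H-be_n|^2\le Cr^nE$. After an odd reflection, interior estimates give $|\nabla H-\nabla H(\xi)|^2\le C\lambda^2E$ in $B_{\lambda r}^+(\xi)$, for $\lambda\le\frac14$. Since $\nabla H(\xi)$ is parallel to $e_n$, we conclude that
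\[
E(\xi,\lambda r)\le C\lambda^2E+C_R\lambda^{-n}E^{1+\gamma}.
\]
We can therefore choose $\lambda$, and then $\varepsilon_0>0$, so that $E(\xi,r)\le\varepsilon_0$ implies $E(\xi,\lambda r)\le\lambda^{3/2}E(\xi,r)$. This implication can be iterated.

By \eqref{eq:blowup} and \eqref{eq:layer}, $E(\xi,r)\to0$ as $r\to0$, for each $\xi$. Also, $E(\tilde\xi,r/2)\le2^nE(\xi,r)$ when $|\tilde\xi-\xi|<r/2$. So the iteration can be started at a common scale in a neighborhood of each point. By compactness, $E(\xi,r)\le C_Rr^{3/2}$ for all $|\xi|\le R$ and $r\le1$. Covering $D_{R,t}$ by $C_Rt^{1-n}$ half-balls of radius $2t$, we obtain \eqref{eq:tangential}.

\smallskip
\emph{Step 5. Stability up to the boundary.}
Let $z=x\cdot\nabla v$, and let $\eta\in C_c^{0,1}(B_R)$, not necessarily zero on $\{x_n=0\}$. By Lemma \ref{lem:identities}, $\cI(v,\eta\chi_t)\ge0$. For small $t$, the terms containing $\nabla\chi_t$ are bounded by a constant, depending on $\eta$, times
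\[
\int_{D_{R,2t}}\frac{z^2}{t^2}+|\nabla v|^2\le C\int_{D_{R,2t}}\frac{R^2}{t^2}|\nabla'v|^2+|\nabla v|^2\le C_Rt^{1/2}.
\]
Here we used \eqref{eq:tangential} and \eqref{eq:layer}. Letting $t\to0$ gives $\cI(v,\eta)\ge0$, with the integral taken over $\R^n_+$.

Now let $0<s<R$ and $\eta=\max\{|x|,s\}^{(2-n)/2}\zeta(x/R)$, where $\zeta\in C_c^\infty(B_2)$ equals $1$ in $B_1$. The integrand of $\cI(v,\eta)$ is nonpositive in $B_s^+$. In $B_R^+\setminus B_s$ it equals
\[
\left(\frac{(n-2)^2}4-2(n-2)\right)\frac{z^2}{|x|^n}=-\frac{(n-2)(10-n)}4\,\frac{z^2}{|x|^n},
\]
and in $B_{2R}^+\setminus B_R$ it is at most $CR^{2-n}|\nabla v|^2$. Since $3\le n\le9$, letting $s\to0$ and using \eqref{eq:large} we obtain
\begin{equation}\label{eq:radial}
\int_{B_R^+}\frac{z^2}{|x|^n}\le CR^{2-n}\int_{B_{2R}^+}|\nabla v|^2\le C\qquad\text{for all }R>0.
\end{equation}

\smallskip
\emph{Step 6. Blow-down.}
The functions $w_R(x):=v(Rx)$ belong to $\cS$ and take values in $[0,1]$. By Lemma \ref{lem:compact}, they converge to some $w\in\cS$ along a sequence $R_j\to\infty$. By \eqref{eq:radial}, $|x|^{-n}z^2$ is integrable in $\R^n_+$, and hence $x\cdot\nabla w=0$. So $w$ is harmonic, by Lemma \ref{lem:homogeneous}.

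The first bound in \eqref{eq:large} is invariant under this scaling, so it also holds for $w$. Thus $w$ is a bounded harmonic function in $\R^n_+$ with zero boundary values almost everywhere, and $w\equiv0$.

The second bound in \eqref{eq:large} gives $\int_{D_{2,t}}|\nabla w_R|^2\le Ct$, uniformly in $R$. Together with $w_{R_j}\to0$ in $H^1_{\rm loc}(\R^n_+)$, this yields
\[
R_j^{2-n}\int_{B_{2R_j}^+}|\nabla v|^2=\int_{B_2^+}|\nabla w_{R_j}|^2\to0.
\]
By \eqref{eq:radial}, $z\equiv0$, so $v$ is constant along rays from the origin. Since $v\le Lx_n$, it follows that $v\equiv0$, a contradiction.
\end{proof}

\end{document}
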